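\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\overline{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\Sop}{\mathsf{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\head}[1]{\bigskip\centerline{\bf #1}\bigskip}

\begin{document}

\title{\Large THE CREPANT RESOLUTION CONJECTURE FOR VIRTUAL CYCLES\\ AND FLAGS OF ANY DIMENSION MODULO AN INVOLUTION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the quotient of a smooth projective variety by an involution whose fixed locus has codimension $c\geq 2$. We compare the virtual cycles of the quotient orbifold with those of the natural resolution of $X$, in every genus, inside the Chow groups of the moduli space of stable maps to $X$. For $c=2$ the two generating series are expansions of a single rational function with values in these Chow groups. This lifts the Crepant Resolution Conjecture from numbers to algebraic cycles. For $c>2$ there is no crepant resolution, and we prove an invertible formula whose correction terms come from $c-2$ copies of the fixed locus. The results apply to flags in a vector space of any dimension $\geq3$ modulo orthogonal complement. Gillam's theorem is the numerical, genus zero case in dimension $3$.
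\end{abstract}

\section{Introduction}\label{s:intro}

Let $V$ be a complex vector space of dimension at least $3$ with a non-degenerate symmetric or skew form. Passing to orthogonal complements is an involution of the manifold $F$ of complete flags in $V$. For $\dim V=3$, W.~D.~Gillam \cite{Gi} verified the Crepant Resolution Conjecture (CRC) of J.~Bryan and T.~Graber \cite{BG} for $[F/\ZZ_2]$ by computing the genus zero invariants on both sides. Our goal is to show that this equality of numbers comes from an equality of virtual cycles, in every genus, and to find what replaces it for larger $V$, where $F/\ZZ_2$ usually has no crepant resolution.

We will use nothing special about flags. Let $M$ be a smooth projective variety with an involution whose fixed locus $Z$ has pure codimension $c\ge2$ and normal bundle $N$. Put
$$\X=[M/\ZZ_2],\qquad X=M/\ZZ_2,\qquad Y=(\mathrm{Bl}_ZM)/\ZZ_2 .$$
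The resolution $r:Y\to X$ has exceptional divisor $E=\PP(N)$, with normal bundle $\OO(-2)$. Set $h=-E/2$. Then $K_Y=r^*K_X-(c-2)h$, so $r$ is crepant exactly when $c=2$.

A marked point will carry either the insertion $1$ (it is then untwisted and unconstrained) or a \emph{supported} insertion, which forces it to lie over $Z$. On $Y$ the supported insertions are $h,\dots,h^c$, where $h^j$ acts as $-\frac12h^{j-1}$ times the refined Gysin map of $E\subset Y$. On $\X$ they are $D$, which requires the marking to be twisted, and $\ee$, the Gysin map of $[Z/\ZZ_2]\subset\X$ at an untwisted marking. We allow combinations of supported insertions with coefficients in $A^*(Z)$. Let $\beta\in H_2(X,\ZZ)$, and assume $\beta\ne0$ or $2g-2+n>0$. For a supported formal parameter $\tau$ define
\begin{align}
\Omega^Y_{g,\beta}(\phi_1,\dots,\phi_n)&=\sum_{r_*\gamma=\beta}q^{h\cdot\gamma}\,\mathrm{st}_*\big(\phi_1\cdots\phi_n\cap[\M_{g,n}(Y,\gamma)]^\vir\big),\label{OY}\\
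\Omega^{\X,\tau}_{g,\beta}(\phi_1,\dots,\phi_n)&=\sum_{k\ge0}\frac1{k!}\,\mathrm{st}_*\big(\phi_1\cdots\phi_n\,\tau^{k}\cap[\M_{g,n+k}(\X,\beta)]^\vir\big).\label{OX}
\end{align}
Here $\tau$ is inserted at each of the last $k$ markings, and $\mathrm{st}$ forgets these, projects to $X$ and stabilizes. Twisted stable maps are as in \cite{AGV}, without sections of the marked gerbes. Both series take values in the Chow group, with complex coefficients, of the closed substack of $\M_{g,n}(X,\beta)$ on which the supported markings map to $Z$.

\begin{thm}\label{t:crepant}
Let $c=2$. Then $\Omega(q)=\Omega^Y_{g,\beta}(1^{\otimes n-m},h^{\otimes m})$ is the expansion at $q=0$ of a rational function with values in a finite-dimensional subspace of the Chow group. This function is regular on $\CC^*\setminus\{1\}$ and satisfies $\Omega(1/q)=(-1)^m\Omega(q)$. Moreover
$$\Omega(-e^{\ii x})=(-\ii)^m\,\Omega^{\X,xD}_{g,\beta}(1^{\otimes n-m},D^{\otimes m}).$$
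\end{thm}

For $c=2$ we have $H^*(Y)=H^*(X)\oplus hH^*(Z)$ and $H^*_{orb}(\X)=H^*(X)\oplus DH^*(Z)$. Integrating cohomology classes against Theorem~\ref{t:crepant} therefore gives the CRC in all genera, with $h\mapsto-\ii D$ and $q=-1$. (If $Z$ is disconnected, each component may be given its own $q$ and $x$, since the proof treats the components independently.) The theorem says much more than this. For instance, it holds separately on each connected component of $\M_{g,n}(X,\beta)$, and it determines homologically trivial cycles, which numerical invariants cannot see.

\begin{thm}\label{t:general}
Let $c>2$. Then $\Omega^Y_{g,\beta}(\phi_1,\dots,\phi_n)$ is a Laurent polynomial in $q$, and it equals the sum over stable graphs \eqref{main} below. The vertices carry virtual cycles of $\X$ and of $c-2$ copies of $Z$, and the weights are universal series in the Chern classes of $N$. Given these Chern classes and the virtual cycles of $Z$, the cycles $\Omega^Y$ and $\Omega^{\X,0}$ determine each other.
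\end{thm}

There is no hypothesis on $N$, no torus action on $M$, and no assumption on quantum cohomology. We do not treat groups other than $\ZZ_2$.

Besides \cite{Gi}, the genus zero CRC was proved for $\mathrm{Sym}^2\PP^2$ by J.~Wise \cite{W} and for toric complete intersections in \cite{CIJ}. F.~Perroni \cite{Pe} compared the degree zero rings for transversal $A_1$ singularities. Results in all genera are known for surface singularities of types $A$ and $D$ \cite{Z,BM}, for compact weak Fano toric orbifolds \cite{CI}, and for $\mathrm{Sym}^n\CC^2$ \cite{PT}. The shape of Theorem~\ref{t:general} is suggested by the genus zero results on discrepant toric transformations \cite{AS} and on blowups \cite{Ir}. Blowup formulas for virtual cycles under positivity conditions appear in \cite{LY}.

Several ideas in the proof are borrowed. Reduction to a local model by degeneration goes back to \cite{LR}, and a genus zero splitting principle for flops is proved, differently, in \cite{LLQW}. Our graph sums are relative versions of Givental's \cite{G2,PPZ,CGT}, and identifying their weights through stable cohomology is Teleman's idea \cite{Te}. Lemma~\ref{l:disc} is a relative of the comparison of disc invariants in \cite{BCR}.

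Section~\ref{s:graphs} sets up graph sums. In Sections~\ref{s:X} and~\ref{s:Y} we use them to compute the local theories of $\X$ and $Y$ along $Z$. Section~\ref{s:change} constructs the change of variables, and Section~\ref{s:global} proves both theorems. We return to flags in Section~\ref{s:flags}.

\section{Graph Sums}\label{s:graphs}

Let $T=(\CC^*)^c$ act on $\CC^c$ with weights $\lambda_1,\dots,\lambda_c$, and let $A$ be the ring of symmetric polynomials in the $\lambda_i$. Let $B$ be a smooth projective variety carrying a rank $c$ bundle $N$ with Chern roots $\ell_i$. A function of the $\lambda_i$ gives a class on $B$: substitute $\lambda_i+\ell_i$ and take the Taylor expansion. If $N$ is a sum of line bundles we may work $T$-equivariantly and use any function. In general we use symmetric functions and then set every $\lambda_i$ equal to $\lambda$, the weight of the scalar action on $N$.

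Let $\pi:\M_{g,n+1}(B,\beta)\to\M_{g,n}(B,\beta)$ be the universal curve, with sections $\Sigma_i$. For a power series $f(z)$ whose coefficients are classes on $B$, put $\nabla f=(f(z)-f(0))/z$ and $\kappa[f]=\pi_*f(\psi_{n+1})$. The coefficients of $f(\psi_i)$ are always pulled back by the $i$th evaluation map. The usual comparison formulas are
\begin{equation}\label{comp}
\kappa[f]=\pi^*\kappa[f]+\nabla f(\psi_{n+1}),\qquad f(\psi_i)=\pi^*f(\psi_i)+\Sigma_i\,\pi^*\nabla f(\psi_i),\qquad \psi_{n+1}\Sigma_i=0 .
\end{equation}

Let $H$ be a vector space with a non-degenerate symmetric pairing and a vector $1$. Suppose we are given a finite set of colours and power series $w_a(z)$, $L_a(\phi;z)$ and $P_{ab}(z,z')=P_{ba}(z',z)$, where $a,b$ are colours and $L_a$ is linear in $\phi\in H$. The \emph{graph sum} $\G(\phi_1,\dots,\phi_n)$ runs over stable graphs $G$ for maps to $B$ with coloured vertices. Each term is $1/|\mathrm{Aut}\,G|$ times the push-forward to $\M_{g,n}(B,\beta)$ of the virtual class of the stratum, multiplied by $\exp\kappa[w_a]$ at each vertex, $L_a(\phi_i;\psi)$ at each leg, and $P_{ab}(\psi,\psi')$ at each edge.

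A \emph{frame} is a collection of $\dim H$ functionals $\Phi_a=e^{-u_a/z}L_a(\,\cdot\,;z)$, with $L_a(1;0)$ invertible and $(L_a(z),L_b(-z))=\delta_{ab}$ in the dual pairing. Its graph sum has weights
\begin{equation}\label{weights}
w_a=u_a-z\log L_a(1;z),\qquad P_{ab}=\frac{\delta_{ab}-(L_a(z),L_b(z'))}{z+z'}.
\end{equation}
This sum depends only on the functions $\exp(\partial u_a/\partial\lambda_i)$ and on each $L_a$ up to sign. So branches of logarithms and square roots will not matter. When $B$ is a point, the genus zero three-point graph sum defines a product $\star$ on $H$. It is characterized by $L_a(\phi\star\phi';0)=\epsilon_a(\phi)L_a(\phi';0)$, where $\epsilon_a(\phi)=L_a(\phi;0)/L_a(1;0)$.

\begin{lem}\label{l:forget}
For the graph sum of a frame, $\G(\phi_1,\dots,\phi_n,1)=\pi^*\G(\phi_1,\dots,\phi_n)$. The class $\pi_*\G(\phi_1,\dots,\phi_n,\phi)$ is the derivative of $\G(\phi_1,\dots,\phi_n)$ along the following vector field, which is tangent to the space of frames:
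\begin{equation}\label{flow}
\dot u_a=\epsilon_a(\phi),\quad z\dot L_a=\epsilon_a(\phi)L_a-L_a(\phi\star\cdot\,);\qquad\text{that is,}\quad -z\dot\Phi_a=\Phi_a(\phi\star\cdot\,).
\end{equation}
\end{lem}

\begin{proof}
Let $\epsilon$ be the diagonal matrix of the $\epsilon_a(\phi)$. If the last leg lies on a vertex which is stable without it, apply \eqref{comp}. Otherwise it lies on a contracted trivalent rational vertex, of total weight $\epsilon_b(\phi)$, inserted in a leg or an edge. So $\G(\phi_1,\dots,\phi_n,\phi)$ has three kinds of terms. The first are pulled back, and multiplied by $L_a(\phi;\psi_{n+1})/L_a(1;\psi_{n+1})=\dot w_a(\psi_{n+1})$. In the second and third the new point sits at a marking or at a node, whose weight is replaced by
$$\epsilon\nabla L(z)+P(z,0)\epsilon L(0)\qquad\text{or}\qquad\epsilon\nabla_zP+(\nabla_{z'}P)\epsilon+P(z,0)\epsilon P(0,z').$$
Write $L(z)=K(z)L(0)$, so that $P=(1-K(z)K(z')^t)/(z+z')$. The two expressions become
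$$\frac{[\epsilon,K(z)]}{z}L(0)=\dot L,\qquad \frac{-1}{z+z'}\left(\frac{[\epsilon,K(z)]}{z}K(z')^t+K(z)\frac{[\epsilon,K(z')]^t}{z'}\right)=\dot P .$$
As $\dot P$ is a power series, the vector field is tangent to frames. Pushing forward gives the second claim. For $\phi=1$ we have $\dot w=1$ and $\dot L=\dot P=0$, which gives the first.
\end{proof}

\begin{lem}\label{l:tails}
Let $\pi_k$ forget $k$ markings. For any series $w,t,f_1,\dots,f_n$,
$$\sum_k\frac{s^k}{k!}\pi_{k*}\Big(e^{\kappa[w]}\prod_{i\le n}f_i(\psi_i)\prod_{j\le k}t(\psi_{n+j})\Big)=e^{\kappa[w_s]}\prod_{i\le n} f_{i,s}(\psi_i).$$
Here $w_s,t_s,f_{i,s}$ start at $w,t,f_i$, we have $\partial_sw_s=e^{\nabla w_s}t_s$, and $t_s$ and the $f_{i,s}$ solve $\partial_sf_s=(\partial_sw_s)(0)\nabla f_s$. If $t(0)=0$, then $w_s(0)$ and $f_{i,s}$ are constant and $e^{-\nabla w_s}=e^{-\nabla w}-st/z$.
\end{lem}

\begin{proof}
The two sides agree at $s=0$. For every $n$, both satisfy $\partial_s\langle f_1,\dots,f_n\rangle=\pi_*\langle f_1,\dots,f_n,t\rangle$: the left by definition and the right by \eqref{comp}.
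\end{proof}

\section{Local Gromov-Witten Theory of $\X$}\label{s:X}

The equivariant orbifold cohomology of $[\CC^c/\ZZ_2]$ is $H_\X=A1\oplus AD$. Here $\ee=\prod\lambda_i$, and the pairing is $(1,1)=1/(2\ee)$, $(1,D)=0$, $(D,D)=1/2$. The supported insertions form the dual lattice $H^s_\X=A\ee\oplus AD$. We write $1_k$ for $1$ or $D$ according as $k$ is even or odd, and we extend scalars without comment.

Define $\Theta^{\X,\tau}$ on $\M_{g,n}(B,\beta)$ as in \eqref{OX}, for the target $[N/\ZZ_2]\to B$. That is, we use stable maps to $B\times B\ZZ_2$ and divide by the equivariant Euler class of $R\pi_*(N\otimes\mathrm{sign})$.

For $\alpha\in\{0,\frac12\}$ put
$$\Gamma_\alpha(\mu)=\mu^{\alpha-1/2}\exp\Big(\frac{\mu\log\mu-\mu}{z}+\sum_{k\ge1}\frac{B_{2k}(\alpha)}{2k(2k-1)}\frac{z^{2k-1}}{\mu^{2k-1}}\Big),$$
where $B_{2k}$ are the Bernoulli polynomials. By Stirling's formula this is the stationary phase expansion of $(2\pi z)^{-1/2}\int e^{-\xi/z}\xi^{\mu/z+\alpha}d\xi/\xi$. We use the Grothendieck--Riemann--Roch formula for the universal twisted curve \cite{Ch,Ts}, exponentiated into a sum over graphs as in \cite[\S2]{JPPZ}. In our notation it makes two statements.
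\begin{itemize}
\item[(a)] For a bundle on $B$ with equivariant Chern roots $\mu_j$, the inverse Euler class of $R\pi_*$ is the graph sum of the one-colour frame $\Phi(1)=\prod\Gamma_0(\mu_j)$, with $(1,1)=\prod\mu_j^{-1}$.
\item[(b)] $\Theta^{\X,0}$ is the graph sum of the frame
\begin{equation}\label{orbinit}
\Phi^0_\pm(1)=\tfrac12\prod_i\Gamma_0(\lambda_i),\qquad\Phi^0_\pm(D)=\pm\tfrac12\prod_i\Gamma_{1/2}(\lambda_i).
\end{equation}
\end{itemize}
In (b), summing over the colours imposes an even number of twisted half-edges at each vertex. It also produces the usual factors $2^{2g(v)-1}$ per vertex and $2$ per edge.

Let $\langle\!\langle\ \rangle\!\rangle$ denote genus zero invariants of the fibre $[\CC^c/\ZZ_2]$, summed over extra insertions of $\tau$. Define
\begin{equation}\label{S}
(\Sop_\tau\phi,\phi')=(\phi,\phi')+\Big\langle\!\Big\langle\phi,\frac{\phi'}{-z-\psi}\Big\rangle\!\Big\rangle .
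\end{equation}
Call a functional $\Phi$ \emph{flat} if $-z\partial_\phi\Phi=\Phi(\phi\star\cdot\,)$ for the quantum product. The flat functional with value $\Phi^0$ at $\tau=0$ is $\Phi^0\circ\Sop_\tau$ \cite{G2}.

\begin{lem}\label{l:orb}
The functionals $\Phi^\X_\pm=\Phi^0_\pm\circ\Sop_\tau$ form a frame, and its graph sum is $\Theta^{\X,\tau}$.
\end{lem}

\begin{proof}
Let \eqref{orbinit} flow for a formal time $s$ along \eqref{flow} with $\phi=\tau$. By Lemma~\ref{l:forget} the resulting graph sums satisfy $\partial_s\G(\dots)=\pi_*\G(\dots,\tau)$. So does $\Theta^{\X,s\tau}$, and the two agree at $s=0$ by (b). Hence they are equal. In particular $\star$ is the quantum product, so \eqref{flow} is the equation for flatness.
\end{proof}

\section{Local Gromov-Witten Theory of $Y$}\label{s:Y}

The fibre is now $\OO_{\PP^{c-1}}(-2)$. It has $H_Y=A[h]/\prod(h+\lambda_i)$ and $(\phi,\phi')=\int_{\PP^{c-1}}\phi\phi'/(-2h)$. The supported insertions again form the dual lattice $H_Y^s=hH_Y$. We have $(1,1)=1/(2\ee)$ and $(1,h^j)=0$ for $0<j<c$, and the pairing on the span of these $h^j$ is unimodular. So on both sides the inverse pairing has the form
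\begin{equation}\label{eta}
\eta^{-1}\in 2\ee\,(1\otimes1)+H^s\otimes_A H^s .
\end{equation}
Define $\Theta^Y$ on $\M_{g,n}(B,\beta)$ as in \eqref{OY}, using stable maps to $\PP(N)$ and dividing by the equivariant Euler class of $R\pi_*\OO(-2)$. Define $\Sop$ by \eqref{S}, now summing over degrees with weight $q$.

Put $\vartheta=-zq\partial_q$, so that flatness means $\vartheta\Phi=\Phi(h\star\cdot\,)$. The fundamental solution is $q^{-h/z}\Sop$. Set
$$y=q^{-1/2}\quad(c>2),\qquad y=q^{-1/2}+q^{1/2}\quad(c=2).$$
Givental's mirror theorem for concave bundles \cite{G1} states that
$$q^{-h/z}\Sop1=y^{2h/z}\sum_{d\ge0}y^{-2d}\frac{\prod_{k=0}^{2d-1}(-2h+kz)}{\prod_i\prod_{k=1}^d(\lambda_i+h-kz)} .$$
It follows that flat functionals $\Phi$ correspond to solutions $f=\Phi(1)$ of
\begin{equation}\label{PF}
z^2\partial_y^2f=\prod_i\big(\lambda_i+\tfrac z2\,y\partial_y\big)f .
\end{equation}
Applying $\vartheta^j$ to the mirror formula and expanding at $z=\infty$ shows that $\Phi(h^j)=Q_jf$ for $j<c$. Here $Q_j=\vartheta^j$, except that $Q_{c-1}=\vartheta^{c-1}-2q\vartheta$ when $c>2$.

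\head{Split bundles}

\begin{lem}\label{l:split}
If $N$ is a sum of line bundles, $\Theta^Y$ is the graph sum of a flat frame, independent of $B$ and $N$, with
\begin{equation}\label{Yinit}
\Phi^Y_a(1)=q^{\lambda_a/z}\,\Gamma_0(2\lambda_a)\prod_{i\ne a}\Gamma_0(\lambda_i-\lambda_a)\,(1+O(q)),\qquad a=1,\dots,c .
\end{equation}
\end{lem}

\begin{proof}
We first show that $\Theta^Y$ is a graph sum with some universal weights. Apply $T$-localization \cite{GP}. A fixed map consists of curves in the $c$ fixed sections of $\PP(N)$, joined by covers of coordinate lines in the fibres. The $a$th section has $h=-\lambda_a$ and normal weights $2\lambda_a$ and $\lambda_i-\lambda_a$. Expand the contribution of each curve in it by (a). Including the power of $q$, the frame used is the leading term of \eqref{Yinit}.

Now stabilize over $B$. Each connected piece that gets contracted is a rational tree in one fibre. It joins two surviving half-edges, or joins one to a marking, or is an unmarked tail. Its moduli space is the product of $B$ with the corresponding space for $B$ a point, and its integrand is obtained by substituting $\lambda_i+\ell_i$. Integrating over all such trees therefore gives edge, leg and tail series which do not depend on $B,N,g,n,\beta$. A tail must contain a cover of a line, so the tail series is $O(q)$, and Lemma~\ref{l:tails} with $s=1$ absorbs it. We obtain universal weights $w_a,L_a,P_{ab}$, equal modulo $q$ to those we started from. Put $u_a=w_a(0)$.

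To identify the weights, take $B$ to be a point and restrict to smooth curves. In any fixed degree, the monomials in $\psi,\kappa_1,\kappa_2,\dots$ are linearly independent in $H^*(M_{g,1})$ for $g\gg0$ \cite{Mi,Lo}. The term of colour $a$ depends on $g$ through $\Delta_a^g$, where $\Delta_a=\exp(2\nabla w_a(0))$. The $\Delta_a$ are distinct, since at $q=0$ they are the Euler classes of the tangent spaces at the fixed points. So an identity valid for all $g$ holds colour by colour, as an identity of power series in $\psi$ and the $\kappa_j$.

In this way the Fundamental Class Axiom on $M_{g,1}$ gives $e^{\nabla w_a}L_a(1;z)=1$. The Splitting Axiom on $M_{g,1}\times M_{g',1}$ gives $\delta_{ab}-(z+z')P_{ab}=(L_a(z),L_b(z'))$. Thus the weights come from a frame, and its product $\star$ is the quantum product.

Let $(\delta u,\delta L)$ be the difference between $q\partial_q$ of this frame and the vector field \eqref{flow} for $\phi=h$. By the Divisor Axiom and Lemma~\ref{l:forget}, this variation kills every graph sum. On $M_{g,1}$ we get $\kappa[\delta w_a]L_a+\delta L_a=0$. Comparing coefficients of $g$ and of the $\kappa_j$ gives $\nabla\delta w_a=0$, and hence $\delta L_a=0$.

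Next take $B=\PP^1$, $N=\bigoplus\OO(\nu_i)$, $g=n=0$ and $\beta=[\PP^1]$. With $\partial_\nu=\sum\nu_i\partial/\partial\lambda_i$ we get
$$\sum_a(\partial_\nu\delta u_a)\,e^{\partial_\nu u_a}L_a(1;0)^2=0\qquad\text{for all }\nu\in\ZZ^c .$$
The characters $\nu\mapsto e^{\partial_\nu u_a}$ are distinct, because their orders in $q$ are $-\nu_a$. So $\delta u_a$ is independent of the $\lambda_i$. It is also $O(q)$. Adding a series in $q$ alone to $u_a$ does not change the graph sum, so we may arrange $\delta u_a=0$. The frame is then flat.
\end{proof}

\head{The mirror integral}

On the torus $\{\xi_0^2=\xi_1\cdots\xi_c\}\subset(\CC^*)^{c+1}$ consider
\begin{equation}\label{int}
\frac{1}{2(2\pi z)^{c/2}}\int e^{-W/z}\prod_{i=1}^c\frac{d\xi_i}{\xi_i},\qquad W=y\xi_0+\sum_{i=1}^c(\xi_i-\lambda_i\log\xi_i).
\end{equation}
We use only its formal stationary phase expansions. With $\rho=-y\xi_0/2$, the critical points and the Hessian in the coordinates $\log\xi_i$ are
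\begin{equation}\label{crit}
\xi_i=\lambda_i+\rho,\qquad4\rho^2=y^2\prod_i(\lambda_i+\rho),\qquad\mathrm{Hess}=\Big(1-\frac\rho2\sum_{i=1}^c\frac1{\xi_i}\Big)\prod_{i=1}^c\xi_i .
\end{equation}
Integration by parts replaces a factor $\xi_i$ by the operator $\lambda_i+\frac z2y\partial_y$. So each expansion solves \eqref{PF}.

Near $y=\infty$ use the coordinates $\zeta=y\xi_0$ and $\xi_i$ for $i\ne a$. The factor $\frac12$ in \eqref{int} is absorbed by the Jacobian, and
$$W=2\lambda_a\log y+(\zeta-2\lambda_a\log\zeta)+\sum_{i\ne a}\big(\xi_i-(\lambda_i-\lambda_a)\log\xi_i\big)+O(y^{-2}).$$
So one of the expansions has the form \eqref{Yinit}. A series solution of \eqref{PF} of that form is determined by its leading term. Hence \emph{the $\Phi^Y_a(1)$ are the expansions of \eqref{int} at its $c$ critical points}.

In particular the weights are algebraic functions. The graph sum is symmetric in the critical points, so it is rational in $q^{1/2}$ and the $\lambda_i$. By \eqref{crit}, for generic $y$ there are still $c$ non-degenerate critical points when $\lambda_1=\dots=\lambda_c$. Near this diagonal each weight is a regular symmetric function of the $\lambda_i$. So the graph sum $\G^Y$ of this frame makes sense for every bundle $N$, with the scalar action.

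\head{Arbitrary bundles}

\begin{lem}\label{l:nonsplit}
For every $N$, the class $\Theta^Y$ for the scalar action is the expansion of $\G^Y$ at $q=0$.
\end{lem}

\begin{proof}
Suppose first that $N$ splits. The only denominator in the definition of $\Theta^Y$ is already invertible for the scalar action. So each coefficient of $\Theta^Y$ in $q$ can be restricted to the diagonal. Multiply the identity of Lemma~\ref{l:split} by a denominator of $\G^Y$ which does not vanish identically on the diagonal, and restrict. This proves the split case.

Next we promote both sides to operational Chow classes. Let $C\to S$ be a projective family of prestable pointed curves with a rank $c$ bundle $N$ on $C$. For $\G^Y$ we sum over prestable graphs and use the Gysin maps of the boundary strata, as in \cite{Bae}. For $\Theta^Y$, let $\mathfrak D$ be the stack of contractions of rational trees $C'\to C$ between prestable pointed curves. It is \'etale over the moduli of $C'$ and flat of relative dimension $0$ over the moduli of $C$ \cite{Be1,Be2}. Stable maps $C'\to\PP(N)$ lifting such a contraction form a stack which is proper over $S$ in each degree. The vertical tangent bundle gives it a perfect obstruction theory relative to $\mathfrak D_S$. We define $\Theta^Y$ by flat pull-back to $\mathfrak D_S$, virtual pull-back \cite{Ma}, multiplication by the integrand, and push-forward. By functoriality of virtual pull-back, its value on $[\M_{g,n}(B,\beta)]^\vir$ is the class considered before.

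Take $S$ projective, and twist $N$ by a sufficiently ample line bundle on $C$. This shows that $(C,N)$ is pulled back from the unobstructed locus $U\subset\M_{g,n}(B',\beta')$, where $B'$ is the product of a projective space and a Grassmannian. An operational class on the smooth stack $U$ is determined by its value on $[U]=[U]^\vir$. We draw two conclusions.
\begin{itemize}
\item[(i)] Let $S_k\to S$ be the space of stable degree one maps to the fibres of $C$ with $k$ extra markings. With $1$ inserted at these, both classes on $S_k$ are pulled back from $S$. This follows from the Fundamental Class Axiom and Lemma~\ref{l:forget}.
\item[(ii)] The classes agree if $N$ splits on $C$, for then we can take for $B'$ a product of projective spaces with a split bundle. By deformation over $\mathbb A^1$ to the associated graded bundle, they also agree if $N$ has a complete flag of subbundles.
\end{itemize}

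It remains to compare the classes on $[S]$ for an arbitrary projective variety $S$, since the images of such classes span $A_*(\M_{g,n}(B,\beta))$. We may replace $S$ by an alteration. Then $N$ has a complete flag over the generic fibre. By properness of stable maps to the flag bundle, the flag extends over some $C'\to C$.

We now use de Jong's three point trick \cite{dJ}. Choose finitely many general hypersurface sections of $C'$ so that each component of each fibre has three smooth points at which one of them is \'etale over $S$. After an alteration they give $k$ markings on the generic fibre, and these extend to a stable map $C''\to C'$. The strict transform of each component of a fibre of $C'$ has three special points, so $C''\to C$ is also stable. It defines a section of $S_k\to S$, along which $N$ has a complete flag. Now (i) and (ii) finish the proof.
\end{proof}

\section{The Change of Variables}\label{s:change}

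We now expand at $y=0$. For $c=2$ we take $q^{1/2}=-\ii e^{\ii x/2}$, so that $q=-e^{\ii x}$ and $y=2\sin(x/2)$. Coefficients lie in $\Lambda=A((y^{1/(c-2)}))$, or in $\Lambda=A((y))$ if $c=2$.

Two critical points, labelled $\pm$, tend to $\xi_i=\lambda_i$, $\xi_0=\pm\sqrt{\ee}$. At $y=0$ the integral \eqref{int} and its first derivative factor into Gamma integrals, so
\begin{equation}\label{match}
\Phi^Y_\pm(1)\big|_{y=0}=\Phi^0_\pm(1),\qquad-z\partial_y\Phi^Y_\pm(1)\big|_{y=0}=\Phi^0_\pm(D).
\end{equation}
The other $c-2$ critical points, labelled $b$, have $\rho\sim\rho_b$, where $\rho_b^{c-2}=4q$. Rescale $\xi_i$, $\lambda_i$ and $z$ by $\rho_b$. At $\lambda_i=0$ the critical point is then $\xi_i=1$, with Hessian $1-c/2\ne0$. So $L^Y_b(h^j)$ and $\exp(\partial u_b/\partial\lambda_i)$ are powers of $\rho_b^{1/2}$ times power series in $\lambda_i/\rho_b$ and $z/\rho_b$. In particular these weights have a non-equivariant limit.

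The power series solutions of \eqref{PF} are spanned by the two components of
$$I=\sum_{k\ge0}\frac{(-y)^k}{z^kk!}\prod_{i=1}^c\ \prod_{\substack{0\le j<k\\ j\equiv k\ (2)}}\Big(\lambda_i+\frac{jz}2\Big)\,1_k .$$
The mirror theorem of \cite{CCIT} says that $-zI$ lies on Givental's cone for $[\CC^c/\ZZ_2]$. This means that
$$I=\Sop_\tau v\qquad\text{for some }\tau\in yH_\X[[y]],\quad v\in1+yH_\X[z][[y]],$$
a priori with scalars extended to rational functions of the $\lambda_i$. The coefficient of $y^k$ in this equation reads $I_k=v_k-\tau_k/z+(\text{terms in lower coefficients})$, which determines $v$ and $\tau$ recursively. From now on $\tau$ denotes this series.

An invariant with a supported insertion is an integral over a proper space, so it lies in $A$. By duality, for supported $\tau$ the operator $\Sop_\tau-1$ takes $H_\X$ to $H^s_\X$, and $H^s_\X$ is an ideal for $\star$. As $I-1$ is supported, the recursion shows that $\tau$ and $v-1$ have coefficients in $H^s_\X$.

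Let $H'=H_\X\oplus\bigoplus_bA\varepsilon_b$, where the $\varepsilon_b$ are orthonormal and count as supported. Define $A$-linear maps $R_\X$ and $R$ on $H_Y$ by
$$\Sop_\tau R_\X(h^j)=Q_jI\quad(0\le j<c),\qquad R(z)\phi=R_\X(z)\phi+\sum_bL^Y_b(\phi;z)\,\varepsilon_b .$$
We have $R_\X(1)=v$ and $\vartheta\Sop_\tau\phi=\Sop_\tau(\vartheta\phi+q\partial_q\tau\star\phi)$. So $R_\X$ is polynomial in $z$ at each order in $y$. For the same reason $R(1)-1$ and $R(H_Y^s)$ are supported, with coefficients in $\Lambda[[z]]$.

Suppose $\Phi$ is a flat functional on $H_Y$ and $f=\Phi(1)$ is a power series in $y$. Then $f=\Phi^0(I)$, where $\Phi^0(1)=f(0)$ and $\Phi^0(D)=-zf'(0)$. Applying the $Q_j$ gives
\begin{equation}\label{transfer}
\Phi=\Phi^0\circ\Sop_\tau\circ R_\X .
\end{equation}
By \eqref{match} this yields $\Phi^Y_\pm=\Phi^\X_\pm\circ R_\X$. That is,
\begin{equation}\label{frames}
u^Y_\pm=u^\X_\pm,\qquad L^Y_\pm=L^\X_\pm\circ R_\X .
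\end{equation}
Any frame satisfies $\sum_aL_a(\phi;z)L_a(\phi';-z)=(\phi,\phi')$. So \eqref{frames} gives $(R(z)\phi,R(-z)\phi')=(\phi,\phi')$, and we can define power series
$$\Pi(z,z')=\frac{\eta_{H'}^{-1}-(R(z)\otimes R(z'))\,\eta_{H_Y}^{-1}}{z+z'},\qquad\mathsf t(z)=z(1-v).$$
By \eqref{eta} the terms $2\ee(1\otimes1)$ cancel, and $\Pi$ is supported in both factors.

We can now state the formula. Evaluate elements of $A$ on the Chern roots of $N$. Then
\begin{equation}\label{main}
\Omega^Y_{g,\beta}(\phi_1,\dots,\phi_n)=\sum_G\frac{1}{|\mathrm{Aut}\,G|}\,\mathrm{gl}_{G*}\Delta_Z^!\Big(\prod_{\text{vertices}}\widetilde\Omega\Big)\Big(\bigotimes_{\text{legs}}R(\psi)\phi_i\otimes\bigotimes_{\text{edges}}\Pi(\psi,\psi')\Big).
\end{equation}
The sum is over stable graphs for maps to $X$ whose vertices are coloured either $\X$ or by one of the $c-2$ labels $b$. A vertex of colour $\X$ takes the $H_\X$-components of its inputs and carries
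$$\widetilde\Omega(\dots)=\sum_k\frac1{k!}\pi_{k*}\Omega^{\X,\tau}\big(\dots,\mathsf t(\psi)^{\otimes k}\big).$$
A vertex of colour $b$ takes the $\varepsilon_b$-components and carries $e^{\kappa[w_b]}\cap[\M(Z)]^\vir$. The two sides of each edge are glued by the Gysin map $\Delta_Z^!$ of the diagonal of $Z$. The $\psi$ classes are those of the moduli of stable maps to $X$. Since $\mathsf t(0)=0$, it does not matter whether the $\psi$ classes on legs and edges are applied before or after $\pi_{k*}$.

When $c=2$ we have $I=1-2\arcsin(y/2)D/z+O(z^{-2})$. Hence
$$\tau=xD,\qquad R(1)=1,\qquad R(h)=-\ii D,\qquad\Pi=0,\qquad\mathsf t=0 .$$
Only the graph without edges survives, and \eqref{main} becomes the identity in Theorem~\ref{t:crepant}.

\section{Virtual Cycles of $\X$ and $Y$}\label{s:global}

Let $\mathcal W$ be the blowup of $X\times\mathbb A^1$ along $Z\times0$. Its special fibre is $Y\cup_E\hat N$, where $\hat N$ is the projective completion of the cone $N/\ZZ_2$. The singular locus of $\mathcal W$ is a copy of $Z\times\mathbb A^1$, disjoint from the component $Y$. Giving this locus its orbifold structure produces a degeneration of $\X$, and blowing it up produces a degeneration of $Y$. We extend $h$ and the supported insertions using $Z\times\mathbb A^1$. We extend the $\psi$ classes by pulling them back from the moduli of stable maps to $\mathcal W$, with the $\tau$-markings forgotten.

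We apply the degeneration formula to both families, allowing disconnected curves. It expresses the virtual cycle as a sum of products of relative virtual cycles of the two components, glued along the diagonal of $E$ and weighted by the contact orders. This is \cite{Li}, and \cite{AF} for orbifolds. (The theorem of \cite{AF} is stated numerically; we use the identities of virtual cycles from which it is deduced in \S5 there.) On the component over $\hat N$ we then use relative localization \cite{GV} for the scalar action. Pushing forward to maps to $X$ gives a series $\Omega(\lambda)$ whose coefficients are polynomial in $\lambda$. At $\lambda=0$ it is the class \eqref{OY} or \eqref{OX}.

\head{The outer part of a fixed map}

A fixed map has an \emph{inner} part, lying over $Z\subset\hat N$, and an \emph{outer} part. The outer part consists of curves in the component $Y$, curves in the expansions along $E$, and totally ramified covers of rulings of the cone $\hat N$. Each cover has one point over $Z$, which we call its \emph{end}. The rulings are parameterized by $E$. For a cover of degree $d$, the cotangent line of the coarse curve at the end has class
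$$z_d=-2\mu/d,\qquad\text{where $\mu$ is the equivariant first Chern class of }\OO_E(-1).$$
The two degenerations agree away from $Z\times\mathbb A^1$. So the outer part makes the same contribution for $\X$ and $Y$, apart from the factors $\Phi^0_d$ attached to the covers below, and this contribution involves neither $q$ nor $\tau$.

The divisor $-\hat N$ on $\mathcal W$ is ample over $X\times\mathbb A^1$. It has degree zero on each connected component of the outer part, because contact orders match. There are two consequences. First, only finitely many types of outer part occur for given $g,n,\beta$. Second,
\begin{equation}\label{nonconst}
\text{a connected component of the outer part which has an end is not contracted in $X$.}
\end{equation}

Along a cover of degree $d$ the logarithmic tangent bundle has no $H^1$. For $Y$, the moving part of its $H^0$ has weights $-kz_d$ with $1\le k\le d$. For $\X$, the weights are $\lambda_i+kz_d/2$ with $0\le k<d$ and $k\equiv d$ mod $2$. So a cover whose end is a marking with insertion $\phi$ contributes $\Phi^0_d(\phi)$, where
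$$Y:\ \ \Phi_d^0(\phi)=\frac{q^{-d/2}\,\phi|_{h=-\mu}}{d!\,(-z_d)^d};\qquad\X:\ \ \Phi_d^0(1_d)=\prod_{i=1}^c\prod_{\substack{0\le k<d\\k\equiv d\ (2)}}\Big(\lambda_i+\frac{kz_d}2\Big)^{-1},\quad\Phi^0_d(1_{d+1})=0 .$$
The automorphisms of the cover, $d$ in both cases, are counted with the outer part. In either theory put $L_d=\Phi_d^0\circ\Sop|_{z=z_d}$.

\begin{lem}\label{l:disc}
$L^Y_d(1)$ is a polynomial in $y$, and $L_d^Y=L_d^\X\circ R_\X(z_d)$.
\end{lem}

\begin{proof}
At $h=-\mu$ and $z=z_d$ we have $q^{-h/z}=q^{-d/2}$. So $L^Y_d$ is flat, and $f=L_d^Y(1)$ solves \eqref{PF} with $z=z_d$. Write $f=\sum a_ky^k$, where $k\le d$ and $k\equiv d$ mod $2$. Then
$$a_d=\frac1{d!\,(-z_d)^d},\qquad z_d^2(k+2)(k+1)\,a_{k+2}=a_k\prod_i\Big(\lambda_i+\frac{kz_d}2\Big).$$
For $k<d$ the factors on the right have scalar weight $(1-k/d)\lambda$, so they are invertible. Hence $a_k=0$ for $k<0$. If $j\in\{0,1\}$ is the parity of $d$, the recursion gives $(-z_d)^ja_j=\Phi^0_d(1_d)$, the orbifold value. Now apply \eqref{transfer}.
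\end{proof}

\head{The inner part}

A connected piece of the inner part contributes the local virtual class of Section~\ref{s:X} or~\ref{s:Y}, with $B=Z$. At each attached end it receives the insertion $(\Phi_d^0)^\vee/(-z_d-\psi)$, where $\vee$ denotes the dual vector and $\psi$ is the cotangent class before stabilization. For $\X$, the factor $2$ in $\eta^{-1}$ comes from gluing over $B\ZZ_2$ at an untwisted node, and from the smoothing weight $(-z_d-\psi)/2$ at a twisted node.

Suppose the piece is stable over $Z$, counting ends as markings and ignoring $\tau$-markings. Let $\bar\psi$ be the cotangent class after stabilization. Then $\psi-\bar\psi$ is the divisor on which the point lies on a contracted rational tail \cite{KM}. The identity
$$\frac1{-z_d-\psi}=\frac1{-z_d-\bar\psi}\Big(1+\frac{\psi-\bar\psi}{-z_d-\psi}\Big)$$
and the Splitting Axiom turn the insertion into $L_d^\vee/(-z_d-\bar\psi)$. The piece is now computed by Lemma~\ref{l:orb} or Lemma~\ref{l:nonsplit}.

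The remaining pieces are rational curves in one fibre, or single points. We sum over all of them, using \eqref{S}, the string equation and WDVV respectively \cite{G2}:
$$\begin{array}{ll}
\text{one end and one marking:}&L_d(\phi),\\
\text{one end only:}&-z_dL_d(1),\\
\text{two ends:}&-(L_d,L_{d'})/(z_d+z_{d'}).
\end{array}$$
Covers are not contracted in $\mathcal W$. So at a supported marking our extension of $\psi$ restricts to $\bar\psi$ on a stable piece, and to $z_d$ in the first line of the table. We have proved the following.

\begin{lem}\label{l:extended}
In either theory, $\Omega(\lambda)$ is a sum over outer parts and over ways of completing them by coloured stable vertices mapping to $Z$, edges and legs. The weights are those of \eqref{weights}, with these conventions. An end of degree $d$ is treated as a half-edge with $\psi=z_d$ and functional $L_d$. The term $\delta_{ab}$ is omitted for an edge meeting an end. An end may also be left free, with weight $-z_dL_d(1)$.
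\end{lem}

\head{Proof of Theorems~\ref{t:crepant} and~\ref{t:general}}

For $Y$ the sum in Lemma~\ref{l:extended} involves finitely many cycles, since there are finitely many graphs and $\psi$, $\kappa$ and Chern classes of positive degree are nilpotent. Its coefficients are rational in $q^{1/2}$ and $\lambda$, by Section~\ref{s:Y} and Lemma~\ref{l:disc}.

If $c>2$, the virtual dimension grows by $c-2$ with each power of $q$. So $\Omega^Y(\lambda)$ is a Laurent polynomial in $q$, and it equals this rational function.

If $c=2$, the sum is a Laurent polynomial in $\lambda$ by homogeneity. The critical points are $\xi_1=\xi_2=\pm\xi_0=2\lambda/(2\pm y)$, with Hessian $\lambda\xi_1$. So all weights are regular for $y\ne\pm2$, that is, for $q\in\CC^*\setminus\{1\}$. Each $L(1)$ is a function of $y$, and each $L(h)$ is $q^{1/2}-q^{-1/2}$ times a function of $y$. Since $(q^{1/2}-q^{-1/2})^2=y^2-4$, the edge weights are functions of $y$. Hence the sum is $(q^{1/2}-q^{-1/2})^m$ times a rational function of $y$. This proves the first assertions of Theorem~\ref{t:crepant}.

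We now prove \eqref{main} for all $c$. Use the equivariant Chern roots $\lambda+\ell_i$ in all weights on its right side. For each graph $G$, regard the $\X$-vertices together as one disconnected curve and expand them by Lemma~\ref{l:extended}. We obtain configurations of the same kind as those for $Y$, with two extra pieces of data. One is a set of additional legs carrying $\mathsf t$. The other is a choice of which edges are edges of $G$; these include every edge at a vertex of colour $b$. All such choices occur. Indeed, after cutting the chosen edges, each piece is stable as a map to $X$ by \eqref{nonconst}.

Extend $L^\X_\pm$ and $L^\X_d$ by zero to functionals $L'_\pm$ and $L'_d$ on $H'$, and put $L'_b=(\varepsilon_b,\cdot\,)$. By \eqref{frames} and Lemma~\ref{l:disc},
$$L^Y_\alpha=L'_\alpha\circ R\qquad\text{for every type of half-edge }\alpha\in\{\pm,b,d\}.$$
We sum over the extra data and compare weights with those for $Y$.

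\emph{Legs.} A leg has weight $L'_\alpha(R\phi)=L_\alpha^Y(\phi)$. A marking in the outer part, away from the ends, has insertion $1$ on both sides, because $R(1)-1$ is supported.

\emph{Edges.} An edge is either internal to an $\X$-vertex or an edge of $G$. The two weights add up to
$$\frac{\delta_{\alpha\alpha'}-(L'_\alpha,L'_{\alpha'})}{\psi+\psi'}+(L'_\alpha\otimes L'_{\alpha'})\Pi(\psi,\psi')=\frac{\delta_{\alpha\alpha'}-(L^Y_\alpha,L^Y_{\alpha'})}{\psi+\psi'} .$$
The first term vanishes when $\alpha$ or $\alpha'$ is a label $b$, as it should.

\emph{Free ends.} Such an end either was free already or carried a leg $\mathsf t$. Its total weight is $-z_dL'_d(1)+L'_d(\mathsf t(z_d))=-z_dL^Y_d(1)$.

\emph{Vertices.} Those of colour $b$ have the right weight by definition. A vertex of colour $\pm$ which is unstable without its $k$ legs $\mathsf t$ contributes zero, since it carries $k$ cotangent classes on $\M_{0,k+1}$ or $\M_{0,k+2}$. At the others apply Lemma~\ref{l:tails} with $t=z(L'_\pm(1)-L^Y_\pm(1))$, which is $O(y)$. This replaces $L'_\pm(1)$ by $L^Y_\pm(1)$ in $w_\pm$ and changes nothing else.

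So the right side of \eqref{main} is the expansion of $\Omega^Y(\lambda)$ at $y=0$. Its coefficients are polynomial in $\lambda$, and setting $\lambda=0$ proves \eqref{main}. This completes the proof of Theorem~\ref{t:crepant}.

It remains to invert \eqref{main}. The map $R$ preserves the pairing and respects both the lattices $H$ and their duals $H^s$. So it is an isomorphism on supported insertions over $\Lambda[[z]]$. By allowing the $\phi_i$ to depend on $\psi_i$, we can therefore make each $R\phi_i$ any prescribed insertion for $\X$. In a graph with an edge, each vertex has a smaller value of $2g-2+n+3\deg\beta$, the degree being taken with respect to an ample line bundle. By induction \eqref{main} determines all the classes $\widetilde\Omega$ of $\X$-vertices. At $y=0$ these are the classes $\Omega^{\X,0}$. \qed

\section{Flags of Any Dimension}\label{s:flags}

Take $M=F$. The fixed locus is the variety of complete isotropic flags, and its codimension is as follows.
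$$\begin{array}{c|c|c|c}
\dim V&\text{form}&\dim Z&c\\ \hline
2m+1&\text{symmetric}&m^2&m(m+1)\\
2m&\text{symmetric}&m(m-1)&m^2\\
2m&\text{skew}&m^2&m(m-1)
\end{array}$$
So $c=2$ exactly when $\dim V=3$, or when $\dim V=4$ and the form is skew. In these cases Theorem~\ref{t:crepant} gives the CRC for virtual cycles in all genera. In every other case with $\dim V\ge3$ the quotient is singular, $\mathbb Q$-factorial and terminal. It therefore has no crepant resolution, and Theorem~\ref{t:general} gives the comparison.

Finally let $\dim V=3$ and use the notation of \cite{Gi}. The divisor $E$ has degree $-2$ on the class $(1,0)$ and degree $2$ on the class $(0,1)$. So $h=T_1-T_2$, and the class $(a,d)$ has weight $q^{a-d}$. Setting $q=-1$ thus accounts both for Gillam's specialization $q_1=-1$ and for the sign in his substitution for $q_2$. His linear change of variables is ours, composed with the symmetry $D\mapsto-D$.

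As a check, his invariants $\langle T_2,T_2,T_5\rangle^{a,1}=1,4,1$ for $a=0,1,2$ give
$$q^{-1}+4+q=4-2\cos x=2+2\,\frac{x^2}{2!}-2\,\frac{x^4}{4!}+\cdots .$$
This is symmetric under $q\mapsto1/q$, as Theorem~\ref{t:crepant} requires. Since $S_5$ corresponds to $3T_5$, the first two coefficients are his values $\langle S_1,S_1,S_5\rangle^1=\langle S_2,S_2,S_5\rangle^1=6$.

\end{document}
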